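\documentclass{amsart}
\usepackage{amsfonts,amssymb,amsmath,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{dfi}{Definition}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lm}{Lemma}[section]
\newtheorem{qu}{Question}
\numberwithin{equation}{section}

\newcommand{\rr}{\mathbb{R}}
\newcommand{\zz}{\mathbb{Z}}
\newcommand{\cc}{\mathbb{C}}
\newcommand{\mcc}{\mathcal{C}}
\newcommand{\mw}{\mathcal{W}}
\newcommand{\al}{\alpha}
\newcommand{\ep}{\varepsilon}
\newcommand{\dl}{\delta}
\newcommand{\gm}{\gamma}
\newcommand{\sg}{\sigma}
\newcommand{\tht}{\theta}
\newcommand{\vt}{\vartheta}
\newcommand{\om}{\omega}
\newcommand{\Om}{\Omega}
\newcommand{\vp}{\varphi}

\begin{document}

\title[Zero Angular Momentum Solutions in Every Homotopy Class]
{Zero Angular Momentum Solutions in Every Free Homotopy Class of the Three Body Problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

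\begin{abstract}
Montgomery asked whether every free homotopy class of the collision-free shape space of the planar Newtonian three body problem contains a reduced periodic solution with zero angular momentum. Moeckel and Montgomery realized all classes for nearly equal masses, but their solutions need nonzero angular momentum.

We answer the question affirmatively for almost every choice of masses in which each mass is less than five times the sum of the other two. These masses fill $11/12$ of the mass simplex. The proof requires no symmetry or smallness of the masses and no numerical integration.
\end{abstract}

\maketitle

\section{Introduction} \label{sec:intro}

Three point masses $m_1,m_2,m_3>0$, with positions $x_j\in\cc$, move under Newtonian gravity according to
\begin{equation} \label{newton}
m_j\ddot x_j=\frac{\partial U}{\partial x_j},\qquad U(x)=\sum_{j<k}\frac{m_jm_k}{|x_j-x_k|}.
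\end{equation}
Removing the collisions and dividing by translations and rotations gives the collision-free shape space $\mcc^*$, which has the homotopy type of a sphere with three punctures. A solution is \emph{reduced periodic} if it is periodic modulo rotations. It then realizes a free homotopy class of loops in $\mcc^*$. The following question goes back to Montgomery \cite{Mo98}; see also \cite[Question 1]{Yu17} and \cite[Chapter 3]{Mo24}.

\begin{qu} \label{qu}
Does every free homotopy class of $\mcc^*$ contain a reduced periodic solution of \eqref{newton} with zero angular momentum?
\end{qu}

Two methods have been applied to it.
\begin{itemize}
\item \textbf{Action minimization.} For strong force potentials it realizes nearly all classes \cite{Mo98}. For the Newtonian potential, minimizers tend to have collisions \cite{Mo02}, and the method succeeds only in special classes, such as that of the Figure-$8$ \cite{CM00}. Even for the class $2313$ with two equal masses, Yu's theorem \cite{Yu17} covers the potentials $1/r^{a}$ with $1<a<2$, and needs an unverified hypothesis when $a=1$.

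\item \textbf{Shadowing near triple collision.} Using the chaotic orbits of \cite{Moe89}, Moeckel and Montgomery \cite{MM15} realized every class for nearly equal masses and small \emph{nonzero} angular momentum. The angular momentum is essential to their proof, because it turns a collapsing equilateral triangle into an expanding one. At zero angular momentum, related symbolic dynamics is known in the isosceles problem \cite{SM88}, but there every periodic solution has binary collisions.
\end{itemize}

We prove the following result.

\begin{thm} \label{thm}
For Lebesgue almost every $(m_1,m_2,m_3)$ satisfying
\begin{equation} \label{masses}
\max_j m_j<\tfrac56\,(m_1+m_2+m_3),
\end{equation}
and for every negative energy, each free homotopy class of $\mcc^*$ is realized by infinitely many collision-free reduced periodic solutions of \eqref{newton} with that energy and with zero angular momentum.
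\end{thm}

Condition \eqref{masses} holds on $11/12$ of the mass simplex. The theorem does not settle Question \ref{qu} for all masses. It leaves out the case of one dominant mass, and we do not know whether equal masses belong to the exceptional null set. Our solutions also have many repeated syzygies, so they differ from the solution with four syzygies per period sought in \cite{Yu17}.

The solutions alternate between almost collinear excursions and close approaches to triple collision. The use of the spiraling at the Euler configurations, and of topological rather than hyperbolic shadowing, comes from Moeckel \cite{Moe83, Moe89, Moe07}. What is missing at zero angular momentum is a way through triple collision. This is a global question about the collision manifold, which was studied numerically in \cite{SS91}. We approach it by an argument of Borsuk--Ulam type, which shows that a collapsing Lagrange triangle is always connected to an expanding Euler or Lagrange configuration. We have no control of the homotopy class of the connection, so we arrange to traverse it in both directions and make it cancel. We cannot exclude that only the degenerate connections from Lagrange to Lagrange occur, and we treat that case by a second construction.

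\section{Shape Space and the Collision Manifold} \label{sec:shape}

In this section we fix notation, state three propositions, and deduce Theorem \ref{thm} from them. By scaling, we take the total mass to be $1$ and the energy to be $-1$. Let $\Om$ be the part of the mass simplex where \eqref{masses} holds. For $(j,k,l)$ a cyclic permutation of $(1,2,3)$, put $z_j=x_k-x_l$, $r_j=|z_j|$ and $c_j=m_km_l$. Then $U=\sum c_j/r_j$, the moment of inertia is $I=\sum c_jr_j^2$, and \eqref{newton} becomes
\begin{equation} \label{pairs}
\ddot z_j=-z_j/r_j^3+m_jF,\qquad F=\textstyle\sum_i z_i/r_i^3 .
\end{equation}
The angular momentum is zero throughout.

A \emph{syzygy} of type $j$ is a collinear configuration with $m_j$ in the middle. The list of syzygies of a collision-free path is its \emph{word}, an element of the group $\mw$ generated by the letters $1,2,3$ with relations $11=22=33=\emptyset$. Based at a positively oriented triangle, $\pi_1(\mcc^*)$ is the subgroup of words of even length. It is generated by $13$ and $23$. We call an even word \emph{realized} if it is the word of infinitely many collision-free reduced periodic solutions of energy $-1$.

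\subsection*{Coordinates}
We use the coordinates of Lema\^itre and Waldvogel \cite{Wa82, MM13}. A point $u\in\rr^3$ represents the triangle with sides $r_j=|u|^2-u_j^2$ and signed area $u_1u_2u_3|u|$. The plane $u_j=0$ consists of the syzygies of type $j$, and the axes are the binary collisions. Up to a change of time, the solutions are the orbits in the zero level of the polynomial Hamiltonian
\[
Q(u,p)-r_1r_2r_3\,(U-1),\qquad Q=\frac18\sum_j\frac{r_j}{m_j}\Big(|u|^2p_j^2+(u\times p)_j^2\Big).
\]
Binary collisions are thereby regularized. Let $g_j$ change the signs of $u_j$ and $p_j$. These symmetries generate a group $\Gamma\cong\zz_2^3$, in which we write $-1=g_1g_2g_3$. The even elements of $\Gamma$ do not change the triangle. Time reversal is $R(u,p)=(u,-p)$. The collinear set $\{u_j=p_j=0\}$ is invariant, and all other orbits cross $u_j=0$ transversally.

Following McGehee \cite{Mc74}, put $\rho=\sqrt I$, $u=\sqrt\rho\,w$ and $v=w\cdot p/2=\sqrt\rho\,\dot\rho$. After another change of time, the flow extends analytically to the four-dimensional \emph{collision manifold} $M=\{\rho=0\}$. An orbit in $M$ represents a solution of zero energy up to scaling. Choosing the scale equips the orbit with a \emph{size}, which we also denote by $\rho$.

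On $M$, the function $v$ is proper and increases strictly along nonconstant orbits. A forward orbit either converges to a rest point, or has $v\to\infty$ while $w$ tends to one of the six half-axes. In the second case we say that it ends in an \emph{arm}. The basin of each arm is open.

Let $L^e$ and $E_k^e$ be the Lagrange and Euler ejection rest points with $w$ in the closed positive octant, and let $L^c=RL^e$ and $E_k^c=RE_k^e$ be the collision rest points. All other rest points are $\Gamma$-translates of these. At a rest point $v=\pm\sqrt{2U(w)}$, and the smallest value of $|v|$ is the value $v_L$ at $L^e$.

With $\log\rho$ as time, the exponents in $M$ are as follows \cite{MMS18}. At $L^e$ they are $\mu_1,\mu_2,-n_1,-n_2$, where
\[
\mu_{1,2}=\frac{-1+\sqrt{13\mp12\sqrt\kappa}}4,\qquad n_i=\mu_i+\frac12,\qquad \kappa=1-3(c_1+c_2+c_3).
\]
At $E_k^e$ they are $(-1\pm\sqrt{25+16\nu_k})/4$ along the collinear set, and $-\frac14\pm i\om_k$ across it. Here $\om_k=\frac14\sqrt{8\nu_k-1}$, and $\nu_k>0$ is analytic in the masses. The next lemma is proved in the Appendix.

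\begin{lm} \label{exponents}
For $m\in\Om$, the $\om_k$ are real and positive, and $\mu_2<\mu_1+n_1$. For almost every $m\in\Om$, the $\om_k$ are rationally independent and $(1,\mu_1,\mu_2)$ is Diophantine.
\end{lm}

For all masses, $W^s(E_k^e)$ is a two-sided analytic hypersurface in $M$. The two unstable branches of $E_k^e$ in $M$ are collinear, so they cannot reach another rest point and must end in arms. This gives the following property.
\begin{itemize}
\item[(S)] An orbit of $M$ that starts near a point of $W^s(E_k^e)$, but not on it, ends in an arm that depends only on the side. Hence, in an analytic family of orbits with $v>-v_L$ none of which tends to a Lagrange point, those tending to a given Euler point form a closed analytic subset.
\end{itemize}

Let $\al=w\cdot dp$ on $M$. By homogeneity, the form $\sqrt\rho\,\al=u\cdot dp$ is invariant under the zero energy flow and vanishes on its direction. Also $\al$ is $\Gamma$-invariant and $R^*\al=-\al$. The section $N=M\cap\{v=0\}$ is the unit cotangent bundle of a sphere, and $\al$ is a contact form on $N$. Curves on which $\al$ vanishes are called \emph{Legendrian}.

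\subsection*{The alternative}
No rest point has $|v|<v_L$. Therefore
\[
K=W^u(L^c)\cap N
\]
is an analytic circle depending analytically on the masses, and $W^s(gL^e)\cap N=gRK$ for $g\in\Gamma$.

\begin{dfi}
A \textbf{Lagrange connection} of type $g$ is the orbit $c$ of a point of $K\cap gRK$. Its \textbf{order} is the order of vanishing, along $K$, of the distance to $gRK$. Its \textbf{reverse} is $gRc$, a Lagrange connection of the same type and order.

If $\kappa>0$, the strong unstable curve cuts $W^u(L^c)$ into two open halves. We call $c$ \textbf{positive} if $c$ and its reverse lie in the same half, and \textbf{negative} if they lie in different halves.
\end{dfi}

\begin{prop} \label{prop1}
For almost every $m\in\Om$, at least one of the following holds.
\begin{enumerate}
\item[(i).] $K$ crosses the stable manifold of an Euler ejection point, from one side to the other, at an isolated point of intersection.
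\item[(ii).] There are a positive and a negative Lagrange connection of odd order.
\end{enumerate}
\end{prop}

\begin{prop} \label{prop2}
For almost every $m\in\Om$ satisfying (i), every even word is realized.
\end{prop}

\begin{prop} \label{prop3}
For almost every $m\in\Om$ satisfying (ii), every even word is realized.
\end{prop}

\begin{proof}[Proof of Theorem \ref{thm}]
Free homotopy classes are conjugacy classes in the group of even words. By the three propositions, every even word is realized for almost every $m\in\Om$. Scaling gives all negative energies and all total masses.
\end{proof}

Sections \ref{sec:euler} and \ref{sec:lagrange} contain the tools. The propositions are proved in Sections \ref{sec:p1}--\ref{sec:p3}.

\section{Shadowing near the Euler Configurations} \label{sec:euler}

Fix $m\in\Om$ and put $\chi_k=\frac14-i\om_k$. Near $E_k^e$, choose a complex linear combination $\zeta$ of $w_k$ and $p_k$ such that $w_k=\operatorname{Re}\zeta$ and
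\begin{equation} \label{zeta}
\frac{d\zeta}{d\log\rho}=-\chi_k\zeta+O\big(|\zeta|\operatorname{dist}(\,\cdot\,,E_k^e)\big).
\end{equation}
We define the \emph{amplitude} $A=\lim\rho^{\chi_k}\zeta$ in two situations.
\begin{itemize}
\item For an orbit in $W^s(E_k^e)$ equipped with a size, the limit is taken as $\rho\to\infty$. It vanishes only for collinear orbits.
\item Along an orbit in $W^u(E_k^e)$, which is collinear, the equations for $(w_k,p_k)$ linearize to the \emph{transverse equation}. For its solutions the limit is taken as $\rho\to0$. It identifies the space of solutions with $\cc$.
\end{itemize}
We write $A=\exp(\chi_k\sg+i\tht)$. Multiplying the size by $e^\tau$ adds $\tau$ to $\sg$ and leaves $\tht$ unchanged. On $W^s(E_k^e)$ we have
\begin{equation} \label{flux}
\sqrt\rho\,\al=C_k\,e^{\sg/2}\,d\tht
\end{equation}
for a constant $C_k$. Indeed, in Poincar\'e--Dulac coordinates on this manifold, an analytic form that scales like $\rho^{-1/2}$ is a combination of $\bar\zeta\,d\zeta$ and $\zeta\,d\bar\zeta$, because the collinear stable exponent is less than $-\frac12$. Vanishing on the flow direction determines the combination up to a factor.

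\subsection*{Collinear excursions}
We use the following elementary fact several times.
\begin{itemize}
\item[(M)] Suppose an analytic plane curve crosses the axis of a reflection and does not coincide with its mirror image near the crossing. Then the two curves have an isolated intersection there, of index $\pm1$.
\end{itemize}

\begin{dfi}
A \textbf{block} of type $k$ consists of an orbit $\gm\subset W^u(E_k^e)$ of energy $-1$, an element $g\in\Gamma$, and a $gR$-invariant section which $\gm$ meets at a fixed point of $gR$. We require that, in the collinear part of the section, the curve $W^u(E_k^e)$ and its image under $gR$ have an isolated intersection of index $\pm1$ at this point.
\end{dfi}

A block runs from $E_k^e$ to $gE_k^c$. The map $gR$ acts on the amplitudes of the transverse solutions by a real linear reflection $B_\gm$ of $\cc$, which need not be orthogonal. Its fixed line is its \emph{mirror}.

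An amplitude $A\ne0$ is \emph{clear} if the corresponding solution has $w_k\neq0$ at every binary collision of $\gm$. Small displacements of $\gm$ along this solution are then collision-free, and they define the word of $(\gm,A)$. Here and below, a path is cut off near a translate of an Euler point of type $k$ at a moment when $w_k>0$ after translating back. Different choices change the word by even powers of $k$, which are trivial.

\begin{lm} \label{blocks}
Let $j\neq k$.
\begin{enumerate}
\item[(a).] The homothetic Euler orbit is a block of type $k$ for $g=1$ and for $g=g_k$, with words $\emptyset$ and $k$ respectively. If $g=1$ and $A\ne0$ is on the mirror, then $\chi_kA$ is not an eigenvector of $B_\gm$.
\item[(b).] There is a block of type $k$ for which the nonzero amplitudes on the mirror are clear, with word $j$ or $kjk$.
\item[(c).] For all large $n$ there are blocks $\gm_n$ of type $k$ such that $B_{\gm_n}$ converges to a reflection $B_\infty$, with the following property. Let $A_0\neq0$ be on the mirror of $B_\infty$, and let $A$ be close to $A_0$ but off the mirror. Then for large $n$ all amplitudes in a fixed neighborhood of $A$ are clear for $\gm_n$, with word $(jk)^{\pm n}W_A$. Here $W_A$ is a word of odd length in $j$ and $k$, and the sign depends only on $A_0$.
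\end{enumerate}
\end{lm}

\begin{proof}
Let $l$ be the third index, let $r=r_l$, and let $d$ be the distance from $m_l$ to the center of mass of $m_j$ and $m_k$. Call a collision \emph{inner} if $r=0$ and \emph{outer} if it involves $m_l$. Until the first outer collision,
\begin{equation} \label{concave}
\ddot d\le-d^{-2}.
\end{equation}
The collinear shape potential is strictly convex. So along an orbit of $W^u(E_k^e)$ that is not homothetic, the shape moves monotonically until a binary collision occurs. By (M), applied in the section $v=0$, the homothetic orbit is a block. The last claim of (a) is checked in the Appendix.

The orbits of $W^u(E_k^e)$ whose first collision is inner form an analytic family, with parameter $s\in(0,\infty)$. As $s\to0$ they approach the homothetic orbit, so $\dot d<0$ at the first collision. As $s\to\infty$ they approach an unstable branch in $M$, which never returns to the Euler shape and ends in an arm. Hence for large $s$ the mass $m_l$ escapes, all collisions are inner, and $\dot d>0$ forever \cite{Mc74}.

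For each $n$, consider the set of $s$ whose orbit ends in triple collision after exactly $n$ binary collisions, all of them inner. We claim it is discrete. By \eqref{concave}, both collinear unstable branches of $E_k^c$ have an outer binary collision. So an orbit passing near $E_k^c$ has one too, unless it lies in the local stable manifold. A collinear orbit of negative energy with finitely many binary collisions ends in triple collision. It follows that our set is closed and analytic. It omits all large $s$, so it is discrete.

By (M), every sign change of $\dot d$ at the first collision therefore gives a block, with $g=g_j$ and section $w_j=0$. On the mirror, $p_k=0$ at the collision, so $w_k\ne0$ there. This proves (b).

For (c), let $s_\infty>0$ be the least number such that all orbits with $s>s_\infty$ have only inner collisions and $\dot d>0$. Along the orbit $s_\infty$ we have $d\to\infty$. We also have $\dot d\to0$, because escape with positive speed is an open condition. While $d$ is large, $r$ is bounded, and inner collisions alternate with nondegenerate maxima of $r$. Number these events consecutively.

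Let $[s_n,s_\infty]$ be the maximal interval on which $\dot d\ge0$ at the $n$-th event. Then $s_n\to s_\infty$, and by analyticity the value of $\dot d$ at this event changes sign at $s_n$. So $s_n$ gives a block $\gm_n$. We take $g=g_j$ and the section $w_j=0$ if the event is a collision, and $g=g_k$ and the section $\dot r=0$ if it is a maximum. The block $\gm_{n+1}$ has one more collision than $\gm_n$.

For a transverse solution, let $y$ be the displacement of the inner Jacobi vector perpendicular to the outer one. Let $J$ be the angular momentum of the inner vector, and put
\[
e=-J\dot r-(m_j+m_k)\,y/r .
\]
This is the component of its Laplace vector perpendicular to the outer vector. The pair $(J,e)$ is a linear coordinate on the transverse plane, also at inner collisions. At those collisions $w_k=0$ if and only if $J=0$.

The tidal force on the inner pair is $O(r/d^3)$, and the outer vector turns at the rate $O(J/d^2)$. Hence
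\[
\dot J=O(ry/d^3),\qquad \dot e=-\dot r\dot J+O(J/d^2).
\]
Since $r$ and $r\dot r$ are bounded, $|(\dot J,\dot e)|\le Cd^{-2}|(J,e)|$. By \eqref{concave}, the integral of $d^{-2}$ from time $t$ to the middle of $\gm_n$ is at most $\dot d(t)$. Therefore the linear maps sending $A$ to the value of $(J,e)$ at the middle of $\gm_n$ converge to an isomorphism. At the middle, $gR$ acts by $(J,e)\mapsto(J,-e)$. So $B_{\gm_n}$ converges, and the limiting value of $J$ is nonzero at $A_0$.

For amplitudes near $A_0$ and large $n$, the function $J$ thus has one sign between the $i_0$-th collision and the $i_0$-th from last, where $i_0$ depends only on $A_0$. On this interval the angle between the Jacobi vectors is monotone, so the letters $j$ and $k$ alternate. The values of $J$ at the remaining collisions converge to finitely many nonzero linear functionals of the amplitude. Each of them is either nonzero at $A_0$ or has the mirror as its kernel. So none vanishes at $A$, and the two ends of the word do not depend on $n$.

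The length of the initial part has a parity determined by the sign of $J$ at the $i_0$-th collision, and hence by $A_0$. The whole word has odd length because $g$ is a single sign change. This gives (c).
\end{proof}

\subsection*{Passages}
A \emph{passage} from $k$ to $j$ is a collision-free orbit $c$ in $M$ from $E_k^c$ to $gE_j^e$, for a specified $g\in\Gamma$. Once equipped with a size, it has an initial amplitude $A^-$, which is that of $Rc$, and a final amplitude $A^+$, which is that of $gc$. The reverse $gRc$ is a passage from $j$ to $k$. It has the inverse word, and its two amplitudes are exchanged.

An \emph{arc of passages} is an analytic one-parameter family of passages along which $W^u(E_k^c)$ crosses $W^s(gE_j^e)$ from one side to the other, and which is locally their whole intersection. On an arc, $A^\pm$ are functions of two real variables, the parameter and the size.

\begin{lm} \label{shadow}
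Suppose the $\om_k$ are rationally independent, and fix angles $\beta_1,\beta_2,\beta_3$. Consider a finite cyclic sequence in which arcs of passages alternate with blocks $\gm_i$ of matching types $k(i)$, and the equations
\begin{equation} \label{model}
e^{i\beta_{k(i)}}A^-_{i+1}=B_{\gm_i}\big(e^{i\beta_{k(i)}}A_i^+\big).
\end{equation}
Suppose they have nonzero degree on a relatively compact open set of parameters and sizes. Suppose also that at each solution in this set the amplitudes $e^{i\beta_{k(i)}}A_i^+$ are clear, and the product of the words is the same even word $W$. Then $W$ is realized.
\end{lm}

\begin{proof}
Near $E_k^e$, use $\log\rho$ as time and take coordinates $(\rho,b^u,b^s,\zeta)$ in which $W^s=\{\rho=b^u=0\}$ and $W^u=\{b^s=\zeta=0\}$. Fix a small $\rho_1$. We use Shilnikov's boundary value problem \cite{De89}. Given small $(b^s,\zeta)$, small $s$, and $0<\ep<\rho_1$, there is a unique orbit segment in the chart that starts at $\rho=\ep$ with these stable coordinates and ends at $\rho=\rho_1$, $b^u=s$. It depends continuously on the data. Its stable coordinates decay exponentially from the start, and its unstable coordinates decay exponentially backward from the end, uniformly in $\ep$.

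In particular the initial $b^u$ and the final $b^s$ tend to $0$ with $\ep$. The error coefficient in \eqref{zeta} is integrable, and it is concentrated near the two ends, where the segment converges to orbits in $W^s$ and $W^u$. Let $A$ be the amplitude of the point $(0,0,b^s,\zeta)$ equipped with the size $\ep$. Then the final value of $\zeta$ differs by $o(\ep^{1/4})$ from that of the transverse solution along the orbit $s$ with amplitude $A$.

Take a section of $M$ across the $i$-th arc, with coordinates $(\eta_i,y_i)\in\rr\times\rr^2$ in which the arc is $y_i=0$. Extend it off $M$ and put $\rho=e^{\tau_0+\tau_i}$. Follow this point for fixed times, forward and backward, into the two Euler charts. At each end, after applying $g$ or $R$, take the Shilnikov segment with the same $\rho$ and the same stable coordinates, and with parameter $s_i^\pm$. Continue it to the section of the adjacent block.

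These pieces form a periodic orbit modulo $\Gamma$ if the following hold for every $i$.
\begin{enumerate}
\item At both ends, the coordinate $b^u$ equals the initial $b^u$ of the Shilnikov segment.
\item The two points obtained in the section of $\gm_i$ have collinear components that correspond under $gR$.
\item Their transverse components correspond under $gR$.
\end{enumerate}
For each $i$ these are six equations, and there are six unknowns $(\eta_i,y_i,\tau_i,s_i^\pm)$.

Divide (3) by $e^{\tau_0/4}$. By Kronecker's theorem we can let $\tau_0\to-\infty$ in such a way that $-\om_k\tau_0\to\beta_k$ modulo $2\pi$ for all $k$. The system then converges uniformly on compact sets. The limit of (1) has the isolated solution $y_i=0$, of index $\pm1$, by the definition of an arc. The limit of (2) has an isolated solution of index $\pm1$, by the definition of a block. When these hold, the limit of (3) is equivalent to \eqref{model}. By the product formula the limiting system has nonzero degree. So the original system has solutions for all late terms of the sequence.

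Along a subsequence, these solutions converge to a solution of the limiting system. They have no collisions near the passages. They have none near the blocks either, since the normalized transverse components converge to solutions with clear amplitudes. Their word is $W$. As $W$ is even, they are reduced periodic. Their minimal size tends to $0$, so infinitely many of them are distinct.
\end{proof}

\section{The Lagrange Rest Points} \label{sec:lagrange}

\begin{lm} \label{chart}
For almost every $m\in\Om$ there are analytic coordinates $(\vp_1,\vp_2,\xi_1,\xi_2)$ on $M$ near $L^c$ with the following properties. While the size is multiplied by $\eta$, the flow multiplies $\vp_i$ by $\eta^{-n_i}$ and $\xi_i$ by $\eta^{\mu_i}$. Moreover,
\begin{equation} \label{alpha}
\al=\sum_{i=1}^2\big(n_i\vp_i\,d\xi_i+\mu_i\xi_i\,d\vp_i\big).
\end{equation}
\end{lm}

\begin{proof}
By Lemma \ref{exponents}, the exponents are nonresonant and the small divisors are bounded below by a power of the order. Siegel's theorem \cite{Si52} then gives an analytic linearization. The only monomial forms that scale like $\rho^{-1/2}$ are $\vp_i\,d\xi_i$ and $\xi_i\,d\vp_i$. Their ratios are fixed because $\al$ vanishes on the flow direction. Neither index is absent, since $\al\wedge d\al\ne0$. Rescaling the $\xi_i$ gives \eqref{alpha}.
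\end{proof}

In particular $\al$ vanishes on $W^u(L^c)$ and on $W^s(L^e)$, so $K$ is Legendrian. On a section $\vp_1=\text{const}\neq0$, put $y=\vp_2$ and $h=n_1\vp_1\xi_1+n_2y\xi_2$. Then
\begin{equation} \label{darboux}
\al=dh-\tfrac12\xi_2\,dy,\qquad W^u(L^c)=\{h=\xi_2=0\}.
\end{equation}

\begin{lm} \label{strong}
For almost every $m$, both strong unstable branches of $L^e$ in $M$ end in arms.
\end{lm}

\begin{proof}
These branches form an analytic family over a double cover of the connected set $\{\kappa>0\}$. By (S), those tending to an Euler point of type $k$ form a closed analytic subset. If it has positive measure, it contains a component of the cover. Then for all masses with $\kappa>0$, one of the two branches tends to an Euler point of type $k$. Relabeling the bodies gives the same for each of the three types, which is impossible.
\end{proof}

Call an orbit in $M$ from $L^e$ to $E_k^e$ \emph{direct} if $w_j>0$ along it for both $j\ne k$. Such an orbit has no collision, and its only letter is $k$. Connections from Lagrange to Euler ejection points were studied in \cite{Moe83}. We need them to be direct and transversal.

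\begin{lm} \label{direct}
For almost every $m$ and each $k$, there is a direct orbit along which $W^u(L^e)$ and $W^s(E_k^e)$ meet transversally in $M$.
\end{lm}

\begin{proof}
Take $k=3$, and suppose first that $m_1=m_2$. Two orbits of $W^u(L^e)\cap M$ are isosceles. They cannot return to an equilateral shape, since $2U\ge v^2>v_L^2$. So one of them is a direct orbit to $E_3^e$, and the other is not.

The shape sphere has curvature $4$. In McGehee's time, a normal variation $Y$ of the direct orbit satisfies
\[
Y''+\tfrac12vY'=\big(U_{nn}-4(2U-v^2)\big)Y,
\]
where $U_{nn}$ is the second derivative of $U$ across the isosceles circle. As $m_3\to1$, a constant multiple of $U$ converges near the relevant arc to $\sqrt{r_1^2+r_2^2}\,(1/r_1+1/r_2)$. This function is constant along the arc and has a nondegenerate minimum across it. So for $m_3$ near $1$ the coefficient on the right is positive. A nonzero $Y$ that decays backward then cannot decay forward, and this is transversality. By analyticity, transversality holds for all $m_3$ outside a discrete set.

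Fix such an $m_3$ and let $m_1$ vary. The orbits of $W^u(L^e)\cap M$ form a cylinder over the resulting open segment of masses. By (S), the direct orbits to $E_3^e$ form a proper closed analytic subset of it. Near the isosceles direct orbit, this subset is a single smooth arc.

Continue this arc analytically. The exchange of $m_1$ and $m_2$ reverses the resulting curve. If the curve were closed, the exchange would have a second fixed point on it. But the only fixed direct orbit is the isosceles one, through which the curve passes once. So the curve leaves every compact set, and by symmetry it covers the whole segment. Transversality holds along it outside a discrete set. Fubini's theorem completes the proof.
\end{proof}

Fix these direct orbits. The time reversal of the $k$-th one passes through a point $(\vp,\xi)=(0,a^k)$ of the chart, and $a_1^k\ne0$ by Lemma \ref{strong}. By transversality, $W^u(E_k^c)$ meets a section through this point in an analytic graph $\xi=a^k(\vp)$. Hence, over any point $\vp\neq0$ of the chart, $W^u(E_k^c)$ contains the points
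\begin{equation} \label{sheet}
\xi_i=a_i^k(\eta^{n_1}\vp_1,\eta^{n_2}\vp_2)\,\eta^{\mu_i},\qquad 0<\eta\ll1,
\end{equation}
where $\eta$ is the factor by which the size has shrunk. At $(0,a^k)$ we have $\al=\sum\mu_ia_i^k\,d\vp_i$, which does not vanish on the graph. So $C_k\ne0$ in \eqref{flux}.

We turn to Lagrange connections. We write the action as a weighted sum of three Kepler actions, as in \cite{Ve01}. Let $L_j=\frac12|\dot z_j|^2+1/r_j$, so that the Lagrangian is $\sum c_jL_j$. Call a Lagrange connection \emph{persistent} if it belongs to a smooth family of Lagrange connections over an open set of masses.

\begin{lm} \label{melnikov}
A persistent connection is collision-free. For each $j$, the total variation of $\arg z_j$ along it is less than $2\pi$, and
\begin{equation} \label{ineq}
\int_{t_1}^{t_2}L_j\,dt\le 2\sqrt{2r_j(t_1)}+2\sqrt{2r_j(t_2)}\qquad\text{for all } t_1<t_2 .
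\end{equation}
\end{lm}

\begin{proof}
At zero energy, $\sum c_jL_j=\ddot I$. Integrate this over $[-T,T]$ and vary the masses. The first variation formula remains valid across binary collisions, because the regularization is canonical. It gives
\[
\sum_j\dl c_j\Big(\int_{-T}^TL_j\,dt-\big[2r_j\dot r_j\big]_{-T}^T\Big)
=\sum_jc_j\Big[2\dl(r_j\dot r_j)-\dot z_j\cdot\dl z_j\Big]_{-T}^T .
\]
Since $n_1>\frac12$, at each end we have
\[
z_j=(9/2)^{1/3}|t|^{2/3}e^{i\psi_j}\big(1+O(|t|^{-1/3-\ep})\big)
\]
for some $\ep>0$ and constant angles $\psi_j$. This expansion may be differentiated in $t$ and in the masses. So the right side above tends to $0$.

The left side vanishes also for $\dl c=c$, and $c$ together with the mass variations $\dl c$ spans $\rr^3$. Hence, for each $j$,
\begin{equation} \label{zero}
\int_{-T}^TL_j\,dt-2\sqrt{2r_j(-T)}-2\sqrt{2r_j(T)}\longrightarrow0 .
\end{equation}

Let $\psi(t)$ be the accumulated total variation of $\arg z_j$. Consider the path with polar coordinates $(2\sqrt{2r_j},\psi/2)$ in the metric completion of the universal cover of the punctured Euclidean plane. Its speed is at most $L_j$, with equality exactly when $z_j$ has zero Kepler energy. Applying this outside $[t_1,t_2]$ in \eqref{zero} gives \eqref{ineq}.

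Suppose that $z_j$ vanishes somewhere, or that its argument has total variation at least $2\pi$. Then the distance between the points of the path at $\pm T$ is the sum of their radii, up to $o(1)$. By \eqref{zero}, the path is a shortest path and the Kepler energy is zero. So $z_j$ solves Kepler's equation on some interval, and $F=0$ there by \eqref{pairs}. This means the triangle is equilateral on that interval, and so for all time, which is absurd.
\end{proof}

By Sard's theorem, applied to a stratification of the analytic set of all Lagrange connections, for almost every $m$ all connections are persistent. From this and Lemma \ref{melnikov} we derive the next lemma in the Appendix.

\begin{lm} \label{reference}
There are positive masses $m^*$, not necessarily in $\Om$, that admit no Lagrange connection.
\end{lm}

\begin{lm} \label{parity}
For almost every $m\in\Om$ the following hold.
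\begin{enumerate}
\item[(a).] There are finitely many Lagrange connections. They are collision-free and have $\vp_1\vp_2\neq0$.
\item[(b).] For each $g$, the number of connections of type $g$ and odd order is even. For $g=\pm1$ it is divisible by $4$.
\end{enumerate}
\end{lm}

\begin{proof}
Over a ray in the mass simplex starting at $m^*$, the connections of type $g$ form a closed analytic subset of a cylinder. This subset misses the fiber over $m^*$, so it has dimension at most one. Along each branch not contained in a fiber, the order is constant outside a discrete set. For all but countably many $m$ on the ray, the fiber over $m$ meets the set transversally, at finitely many smooth points where the order has this generic value.

Continue the branch through such a point analytically, starting in the direction of $m^*$. It cannot reach $m^*$, so it returns to the fiber over $m$. In this way the connections over $m$ are the endpoints of compact arcs, and the two ends of an arc have the same type and order.

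Reversal permutes these arcs. An arc mapped to itself would contain a fixed point of $gR$ in $N$. There is none if $g=\pm1$, since $R$ changes the sign of $p\neq0$ and $-R$ changes the sign of $w$. This proves (b).

It remains to exclude $\vp_1\vp_2=0$. On the connected set $\Om\cap\{\kappa>0\}$ we have $n_1<n_2<2n_1$. By Poincar\'e's linearization theorem, the two coordinate axes of $W^u(L^c)$ are defined there and depend analytically on the masses. Suppose a branch of one axis is a connection for a set of masses of positive measure. Then, as in Lemma \ref{strong}, a branch of that axis is a persistent connection for all these masses.

On the line $m_1=m_2$ we have $\sqrt\kappa=|m_1-m_3|$, while the exponent in the isosceles direction is analytic. So each axis is isosceles on one side of the equal masses. We obtain an isosceles solution which, by Lemma \ref{melnikov}, is collision-free for all time. This is impossible, because $r_3$ is then strictly concave.
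\end{proof}

From now on, $m\in\Om$ satisfies the conclusions of all the lemmas above.

\section{Proof of Proposition \ref{prop1}} \label{sec:p1}

We compute a linking number modulo $2$ in two ways.

\subsection*{The linking number}
The form $Q$ vanishes at $p\ne0$ only when $w$ lies on an axis and $p$ is parallel to $w$. So the map $(w,p)\mapsto(w/|w|,p/|p|)$ identifies $M\cap\{v\ge0\}$ with
\[
X=\{(w,p)\in S^2\times S^2:\ w\cdot p\ge0\}
\]
minus six points, one for each arm. The manifold $X$ is a disc bundle over the diagonal $\Delta\cong S^2$, and its boundary is $N$.

Let $D=W^s(L^e)\cap X$. This is a closed disc with boundary $RK$. Write $D'$ for its image under $-1\in\Gamma$. For a loop in $Y=X\setminus(D\cup D')$, let $\lambda\in\zz_2$ be the intersection number of a spanning disc with $D\cup D'$. This defines a homomorphism on $H_1(Y;\zz_2)$, because $H_2(X)$ is generated by $\Delta$ and $\Delta\cdot D=\Delta\cdot D'$. A loop in the basin of an arm contracts to the corresponding added point, so it has $\lambda=0$.

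We claim that $D\cdot\Delta=1$. The sphere $\Delta$ is homotopic, in the interior of $X$, to the sphere $\{p\parallel\nabla I(w)\}$ of states with zero shape velocity. On that sphere $v=\sqrt{2U}\ge v_L$, so it meets $D$ only at $L^e$. The intersection is transversal, since a nonzero stable vector has nonzero shape velocity.

\subsection*{Pushing $K$ off the connections}
Let $K_\ep$ be the image of $K$ under the Reeb flow of $\al$ on $N$ at a small time $\ep>0$. Consider a connection of type $g$ and order $q$. Near $gL^e$, use the chart of Lemma \ref{chart} transported by $gR$. In it the connection has the coordinates $\vp'$ of its reverse, and $\al$ has the opposite sign.

Use the coordinates \eqref{darboux} on a section $\vp_1=\vp_1'$, and parametrize $K$ by $s$, with the connection at $s=0$. Since $K$ is Legendrian, $\xi_2$ vanishes to order exactly $q$ and $h=O(s^{q+1})$. So $\xi_1=O(\xi_2)$. As $\mu_2>\mu_1$, the orbits with small $s\ne0$ leave $gL^e$ close to the strong unstable branch selected by the sign of $\xi_2$. By Lemma \ref{strong} they end in the same arm as that branch.

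On $K_\ep$, the equation $\xi_2=0$ implies $s^q=O(\ep)$, and then $h=-C\ep+o(\ep)$ with $C>0$. So $K_\ep$ misses $gRK$, and it meets $\{\xi_2=0\}$ only where $\xi_1$ has the sign of $-\vp_1'$. Projected to the punctured $\xi$-plane, this piece of $K_\ep$ is homotopically trivial if $q$ is even. If $q$ is odd, it is a half-turn from one strong branch to the other, on the side determined by the sign of $\vp'_1$.

\subsection*{First computation}
We show that $\lambda(K_\ep)=1$. Extend $R|_N$ to the involution
\[
\iota(w,p)=(w,\,2(w\cdot p)w-p)
\]
of $X$. Its fixed set is $\Delta$, while its composition $\iota'$ with $-1\in\Gamma$ has no fixed point.

The loop $K_\ep$ bounds a small deformation $\tilde D$ of the disc $\iota D$. Since $R$ reverses the Reeb flow, $K_\ep$ is disjoint from $gRK_{\ep'}$ for all $0\le\ep'\le\ep$. So we may deform $D$ to $\iota\tilde D$ and $D'$ to $\iota'\tilde D$, and
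\[
\lambda(K_\ep)=\tilde D\cdot\iota\tilde D+\tilde D\cdot\iota'\tilde D .
\]
Put $\tilde D$ in general position. An involution pairs the intersection points of $\tilde D$ with its image, except those in its fixed set. Hence $\tilde D\cdot\iota'\tilde D=0$ and $\tilde D\cdot\iota\tilde D=\tilde D\cdot\Delta=D\cdot\Delta=1$.

\subsection*{Second computation}
Suppose that (i) fails. If $K$ were contained in the stable manifold of an Euler point, (S) would let us push it into one basin, giving $\lambda=0$. So $K$ meets the Euler stable manifolds in finitely many points; we have seen that they do not accumulate at the connections. Near each of these points $K$ stays on one side, and we push it off to that side.

Each arc of $K_\ep$ between consecutive connections now lies in a single basin. Therefore $K_\ep$ is homologous in $Y$ to the sum of the half-turns belonging to the connections of odd order, each completed by two strong branches running to the added points.

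At $gL^e$, the number of half-turns is even by Lemma \ref{parity}. Two half-turns on the same side cancel, and two on opposite sides add up to a meridian of $gD$. This meridian has $\lambda=1$ exactly when $g=\pm1$. So the number of connections of type $\pm1$ and odd order with $\vp_1'<0$ is odd.

These connections come in pairs, each connection with its reverse. A pair contributes an odd number exactly when it is negative. Thus the number of negative pairs is odd. The total number of pairs is even by Lemma \ref{parity}, so the number of positive pairs is odd as well. This gives (ii). \qed

\section{Proof of Proposition \ref{prop2}} \label{sec:p2}

In this section and the next we use that sets described by analytic functions on compact boxes and by real powers are definable in an o-minimal structure with analytic cell decomposition \cite{Mi94, DM96}. Thus a point can be chosen definably from each member of a definable family of nonempty sets. A definable function of one variable is analytic and monotone on some interval $(0,\ep)$, and so are its derivatives. A definable curve has finitely many singular points.

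Let $c$ be the orbit at which $K$ crosses $W^s(gE_j^e)$. It may have binary collisions, and the main point is to find passages near $c$ that have none.

\begin{lm} \label{coprime}
Let $Z$ be the surface of binary collision points of $M$ with $v>-v_L$. No open subset of $Z$ lies in the stable manifold of an Euler point.
\end{lm}

\begin{proof}
Each component of $Z$ is a cylinder on which $w$ is constant and $\al=2\,dv$. Each circle $v=\text{const}$ on it contains collinear points.

We first show that $Z\cap W^s(L^e)$ is countable. Otherwise this analytic set contains an arc. Since $\al$ vanishes on $W^s(L^e)$, the function $v$ is constant on the arc, with $|v|<v_L$. The circle of $Z$ and the circle of $W^s(L^e)$ at this level then share an arc, so they coincide. But a collinear orbit cannot tend to $L^e$.

Remove from $Z$ the countably many points that tend to Lagrange points. Each cylinder remains connected. By (S), the interior of the set of points tending to a given Euler point is closed in what remains. This interior is therefore empty, because points with large $v$ end in arms.
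\end{proof}

There are three direct orbits and only two half-axes $\xi_2=0$. So we can choose $k$ with $a_1^ka_2^k\ne0$. Take a section across $c$ in the chart at $L^c$, with coordinates $(y,\xi_1,\xi_2)$, where $y$ parametrizes a curve in the $\vp$-plane and $c$ is the origin.

In this section $W^s(gE_j^e)$ is the zero set of an analytic submersion $G$, and $G(y,0)$ has a zero of odd order. For every small $\eta$, the restriction of $G$ to the sheet \eqref{sheet} changes sign as $y$ varies. So there is an analytic branch $y(\eta)\to0$ of orbits along which $W^u(E_k^c)$ crosses $W^s(gE_j^e)$.

These orbits can have collisions only near the finitely many collisions of $c$. Each such collision is described by an analytic equation $f(y,\xi)=0$. The germ $G$ is irreducible, and it does not divide $f$ by Lemma \ref{coprime}. So the resultant of $f$ and the Weierstrass polynomial of $G$ is a nonzero convergent power series in $\xi$.

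On the branch we have $\xi_i\sim a_i^k\eta^{\mu_i}$. As $\mu_2/\mu_1$ is irrational, a single monomial of the resultant dominates all the others. Hence the resultant does not vanish for small $\eta$, and the branch is an arc of passages. Its word $V$ is constant. As $\eta\to0$, the phases $\tht^\pm$ of its amplitudes tend to limits $\tht_0^\pm$, and $\sg^+-\sg^-=\log\eta+O(1)$ tends monotonically to $-\infty$. So we may use $\sg^-$ and $\sg^+$ as the two variables on the arc.

By Lemma \ref{blocks}(a),(b), we have three blocks of type $k$ whose words on their mirrors are $k$, and $i$ or $kik$ for each $i\ne k$. For each of them, fix a point where the spiral $\tht=\tht_0^-$ meets its mirror. The three words at these points are involutions that generate $\mw$. Write a given even word as a product $W=W_1\cdots W_n$ of them.

For each factor $W_i$, take in turn the corresponding block, our arc, the homothetic block of type $j$ with trivial word, and the reverse arc. The resulting cyclic sequence has the word $\prod W_iVV^{-1}=W$.

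Consider \eqref{model} with all $\beta_k=0$. For the block of type $j$, fix a point where the spiral $\tht=\tht_0^+$ meets its mirror. Let each $\sg^\pm$ vary in a small interval around the value at the point fixed for the adjacent block. Now lower all the intervals for $\sg^+$ by a large multiple of $2\pi/\om_j$. This multiplies the corresponding amplitudes by a positive number, which we divide out, and it makes $\eta$ small.

In the limit, the equations for different blocks decouple. Each of them asks for an intersection of a logarithmic spiral with its mirror image. These two curves wind in opposite senses, so they do not coincide, and by (M) each equation has degree $\pm1$. So the degree is nonzero before the limit as well, and Lemma \ref{shadow} shows that $W$ is realized. \qed

\section{Proof of Proposition \ref{prop3}} \label{sec:p3}

Near a Lagrange connection, $\sg^+-\sg^-$ stays bounded, so the equations do not decouple. We use instead the three free angles in Lemma \ref{shadow} and the long blocks of Lemma \ref{blocks}(c).

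Relabel the bodies so that $a_1^1$ and $a_1^2$ have the same sign. By (ii), there is a connection $c$ of odd order $q$, with coordinates $\vp$ and with reverse $\vp'$, such that
\begin{equation} \label{signs}
\vp_1a_1^1,\quad \vp_1a_1^2,\quad -\vp_1'a_1^3\quad\text{have the same sign.}
\end{equation}
Let $g$ be its type. Rescale $(\vp_1,\xi_1)$, preserving \eqref{alpha}, so that $c$ meets the section $\vp_1=1$. In the coordinates \eqref{darboux}, it does so at $y=y_0$, and $y_0\ne0$ by Lemma \ref{parity}. We work over a small closed interval around $y_0$, and we keep the names $K$ and $gRK$ for the traces of these circles on the section.

\subsection*{Step 1: two arcs of passages}
A Legendrian graph over $y$ is determined by a function $h(y)$, with $\xi_2=2h'(y)$. We may assume $gRK$ is such a graph. If it is not, replace $(y,h)$ by $(y+\xi_2,h+\xi_2^2/4)$. This preserves \eqref{darboux} and does not affect the estimates below. Then $gRK$ is given by a function $\Phi(y)$ that vanishes to the even order $q+1$ at $y_0$. Suppose it has a minimum there; otherwise replace minima by maxima in what follows.

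For $k=1,2$, let $V_k$ be the sheet \eqref{sheet} in our section. Let $\vt_k$ be the initial phase $\tht^-$ on $V_k$, minus its limit as $\eta\to0$. By \eqref{flux} and \eqref{alpha}, the differential of this phase at $(0,a^k)$ is a nonzero multiple of $\sum\mu_ia_i^k\,d\vp_i$. Since $\mu_2<\mu_1+n_1$, on $V_k$ we have
\begin{equation} \label{expand}
\begin{aligned}
h&=n_1a_1^k\,\eta^{\mu_1}+n_2\,y\,a_2^k\,\eta^{\mu_2}+o(\eta^{\mu_2}),\\
\vt_k&=\text{const}\cdot\big(\mu_1a_1^k\,\eta^{n_1}+\mu_2\,y\,a_2^k\,\eta^{n_2}+o(\eta^{n_2})\big).
\end{aligned}
\end{equation}
By \eqref{flux}, the level curves of $\vt_k$ are Legendrian. They are graphs $h=h_k(y,\vt_k)$, with $\partial_yh_k=O(\eta^{\mu_2})$ and $\partial_{\vt_k}h_k\neq0$.

The same description holds, in the chart at $gL^e$, for the sheet $V^*$ of $W^s(gE_3^e)$. Let $\vt$ be the final phase on $V^*$, minus its limit. It ranges over a one-sided neighborhood of $0$. In our section, its level curves are Legendrian graphs $h=\Phi(y,\vt)$ converging to $gRK$.

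To leading order, $\Phi(y,\vt)-\Phi(y)$ is the value of $\al$ on the displacement between these curves. So it is comparable to $|\vt|^{\mu_1/n_1}$ and has the sign of $-\vp_1'a_1^3$. The same is then true of
\[
H(\vt)=\min_y\Phi(y,\vt).
\]
By \eqref{signs} and \eqref{expand}, for each small $\vt$ there is a unique $\vt_k=f_k(\vt)$ with
\begin{equation} \label{touch}
\min_y\big(\Phi(y,\vt)-h_k(y,\vt_k)\big)=0 .
\end{equation}
The minimizers tend to $y_0$ as $\vt\to0$. At a minimizer the two functions agree to first order, so the two Legendrian curves meet.

Moreover $V^*$ crosses $V_k$ there. To see this, define $\Theta(y)$ by $h_k(y,\Theta(y))=\Phi(y,\vt)$. This analytic function has a strict extremum at the minimizer. Hence $\partial_y\Phi-\partial_yh_k=\Theta'\,\partial_{\vt_k}h_k$ changes sign, and this is half the $\xi_2$-distance from $V_k$.

Choose a minimizer definably. The intersection $V_k\cap V^*$ has dimension one, since otherwise two of the Legendrian graphs would coincide. For small $\vt$ we thus obtain an arc of passages from $k$ to $3$, parametrized by $\vt$. The two arcs are collision-free and have the same word $V$, namely that of $c$.

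On the $k$-th arc, $A^-=S_k(A^+)$, where
\[
S_k(\sg,\vt)=\big(\sg-\ell_k(\vt),\,f_k(\vt)\big)
\]
for some function $\ell_k$. Applying \eqref{flux} at both ends gives $f_k'=\text{const}\cdot e^{\ell_k/2}$. Since $f_k$ is definable and comparable to $\vt$, its derivative has a finite nonzero limit. In particular $S_k$ is a local diffeomorphism.

\subsection*{Step 2: one of the maps $S_k$ has unbounded shear}
From \eqref{touch} and the bound on $\partial_yh_k$ we get $h_k(y_0,f_k(\vt))=H+o(\eta^{\mu_2})$. Put $P=\mu_2/\mu_1$ and eliminate $\eta$ from \eqref{expand} at $y=y_0$. This gives
\[
f_k(\vt)=\text{const}\cdot|H|^{n_1/\mu_1}\Big(1+C\,\frac{a_2^k}{|a_1^k|^{P}}\,|H|^{P-1}+o\big(|H|^{P-1}\big)\Big),
\]
where $C=-\operatorname{sign}(a_1^k)\,y_0\,n_1^{1-P}/(2\mu_1)$ is nonzero and is the same for $k=1,2$.

The numbers $a_2^k/|a_1^k|^P$ are different for $k=1,2$, because the two direct orbits are different orbits in the same half-plane. Also $\vt=o(|H|^{P-1})$, since $\mu_2-\mu_1<n_1$. So $f_1/f_2$ is not of the form $\text{const}+O(\vt)$, and $f_1''$ and $f_2''$ are not both bounded. After relabeling, monotonicity gives $|f_1''|\to\infty$. Hence $|\ell_1'|\to\infty$ as $\vt\to0$.

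\subsection*{Step 3: a hyperbolic periodic point}
Fix an amplitude $A_0$ of type $3$ with small $\vt$. Let $B$ be the reflection of the homothetic block of type $3$ with trivial word. For $k=1,2$, let $B_k$ be the limiting reflection of Lemma \ref{blocks}(c) for type $k$ and $j=3$. We conjugate $B_1,B_2,B$ by rotations $\beta_1,\beta_2,\beta_3$ as in \eqref{model}, keeping their names, so that $B$ fixes $A_0$ and $B_k$ fixes $S_kA_0$. Near $A_0$ put
\[
I_k=S_k^{-1}B_kS_k,\qquad T_k=BI_k .
\]
The map $T_k$ describes a passage from $3$ to $k$, a long block, the passage back, and a homothetic block.

In the coordinates $(\sg,\tht)$, the derivatives of $B_1$ and $B$ at their fixed points are constant matrices $\left(\begin{smallmatrix}a&b\\ c&-a\end{smallmatrix}\right)$ and $\left(\begin{smallmatrix}a'&b'\\ c'&-a'\end{smallmatrix}\right)$ of determinant $-1$. By Lemma \ref{blocks}(a), $c'\neq0$. With $x=-\ell_1'$, we compute
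\[
\operatorname{tr}DT_1(A_0)=-\frac{cc'}{f_1'}\,x^2+2\Big(ac'-\frac{a'c}{f_1'}\Big)x+O(1).
\]
If $c=0$ then $a=\pm1$, so the trace is unbounded in every case. We fix $A_0$ so that it is a hyperbolic fixed point of $T_1$, with eigenvalues $\Lambda^{\pm1}$ and $|\Lambda|>1$.

Consider
\[
T=T_2\,T_1^{2n+2}\,T_2\,T_1^{2n}.
\]
Let $(t_{ij})$ be the matrix of $DT_2(A_0)$ in an eigenbasis of $DT_1(A_0)$. It has determinant $1$, and
\[
\operatorname{tr}DT(A_0)=t_{11}^2\Lambda^{4n+2}+t_{12}t_{21}(\Lambda^2+\Lambda^{-2})+t_{22}^2\Lambda^{-4n-2}.
\]
If $t_{11}=0$ then $t_{12}t_{21}=-1$. So in every case $A_0$ is a hyperbolic fixed point of $T$ for large $n$.

\subsection*{Step 4: moving off the mirrors}
To apply Lemma \ref{blocks}(c), we need an orbit that is off the mirror at each long block. Change $\beta_2$ by a small $\dl\neq0$. Then $T_2A_0=A_0+\dl\,\mathbf e+O(\dl^2)$ with $\mathbf e\neq0$, and $T$ has a unique fixed point near $A_0$, which is hyperbolic.

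Its orbit contains two runs of $T_1$, of lengths $2n$ and $2n+2$. As a cyclic product of the involutions $B,I_1,I_2$, the map $T$ is a palindrome about the middle of each run. By uniqueness, the middle point of each run is fixed by $B$.

A $T_1$-orbit that meets $\operatorname{Fix}B$ at two different times, or meets both $\operatorname{Fix}B$ and $\operatorname{Fix}I_1$, is periodic. For bounded times and near $A_0$, hyperbolicity then forces it to be $A_0$. For the same reason, $DT_1^i\,\mathbf e$ is fixed by $B$ for at most one $i$. We take $n$ larger than this $i$, and then $\dl$ small.

Suppose a point of the orbit is fixed by the involution $I_2$ that is applied to it. Then the following run retraces the preceding one, so it meets $\operatorname{Fix}B$ after both $n$ and $n+1$ steps. It is therefore constant, which gives $I_2A_0=A_0$, a contradiction.

Suppose a point of the orbit is fixed by the involution $I_1$ that is applied to it. Then its run is constant. So the other run starts at $T_2A_0$, and $T_1^iT_2A_0$ is fixed by $B$ for $i=n$ or $i=n+1$. This fails to first order in $\dl$.

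Hence the orbit is off the mirror at every long block.

\subsection*{Step 5: the words}
Write a given even word as $W=\prod_{i=1}^{n'}(13)^{p_i}(23)^{q_i}$. Repeating the orbit of Step 4 $n'$ times gives a nondegenerate solution of \eqref{model}, with the limiting reflections in place of the long blocks. This solution persists when each of them is replaced by a block of Lemma \ref{blocks}(c). The indices of these blocks can be chosen independently, provided all are large.

Between consecutive long blocks the word is $VV^{-1}$, which is trivial. Each long block of type $k$ has a word of odd length in $k$ and $3$. Changing its index by one multiplies this word by $(k3)^{\pm1}$, with a sign that is the same for all blocks of that type. So by choosing the difference of their indices, we can make the product of the words of any two such blocks an arbitrary power of $k3$.

In the $i$-th period, give the first run the word $(13)^{p_i}$ and the second run the trivial word. Give the two blocks of type $2$ the product $(23)^{q_i}$. The total word is $W$, and Lemma \ref{shadow} shows that it is realized. \qed

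\section{Appendix}

\begin{proof}[Proof of Lemma \ref{exponents}]
Consider the Euler configuration with $m_3$ in the middle. We may assume $r_3=1$, $r_1=\frac12+\dl$ and $r_2=\frac12-\dl$, with $\dl\ge0$. Put $P=r_1r_2$. Then $F=(1-2P-P^2)/P^2$ in \eqref{pairs}, and the condition $\ddot z_j=-\Lambda z_j$ reads
\[
\Lambda r_j=r_j^{-2}-m_jF\quad(j=1,2),\qquad \Lambda=1+m_3F .
\]
The transverse linearization of \eqref{pairs} is given by the map $y_j\mapsto y_j/r_j^3-m_j\sum y_i/r_i^3$ on $\{\sum y_j=0\}$. Its eigenvalues are $\Lambda$ and $\Lambda(1+\nu_3)$, and its determinant is $m_1/r_2^3+m_2/r_1^3+m_3/P^3$. Eliminating the masses, we find
\[
\Lambda(1+\nu_3)=\frac{4-2P}{1-2P-P^2}\ge\frac8{1+6\dl^2}.
\]
If $\dl\ge\frac1{48}$, then $\Lambda<r_1^{-3}$ gives $1+\nu_3>(1+2\dl)^3/(1+6\dl^2)>\frac98$. If $\dl<\frac1{48}$ and $m_3<\frac56$, then $F<7.1$ and $\Lambda<7$, so $1+\nu_3>7.9/7>\frac98$. Thus $\om_k>0$ whenever $m_k<\frac56$.

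On $\Om$ we have $\kappa\le\frac7{12}$. So $\mu_1>0.23$ and $\mu_2<0.93$, which gives $\mu_2<\mu_1+n_1$.

Suppose $\sum q_k\om_k=0$ on a set of positive measure, with $q_k\in\zz$. The product of the four numbers $q_1\om_1\pm q_2\om_2\pm q_3\om_3$ is a polynomial in the $\nu_k$, so it vanishes on the whole mass simplex. For $m_1=m_2$ we have $1+\nu_3=8/(1+7m_3)$. If $m_3$ is near $1$, then $\om_3$ is imaginary and nonzero, while $\om_1$ and $\om_2$ are real. Hence $q_3=0$, and by symmetry all $q_k$ vanish.

Finally, $(\mu_1,\mu_2)$ moves with $\sqrt\kappa$ along the circle $(\mu_1+\frac14)^2+(\mu_2+\frac14)^2=\frac{13}8$. An integer affine form of height $n$ is smaller than $n^{-8}$ in absolute value on a subset of this circle of length $O(n^{-4})$. There are $O(n^2)$ such forms, so the Borel--Cantelli lemma gives the Diophantine condition almost everywhere.
\end{proof}

\begin{proof}[End of the proof of Lemma \ref{blocks}(a)]
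Along the homothetic orbit put $x=1-\rho_{\max}/\rho$. The transverse equation for $w_k$ becomes the hypergeometric equation
\[
x(1-x)w''+\tfrac12(1-x)w'-\tfrac12\nu_kw=0,
\]
with parameters $a=-\frac14+i\om_k$, $b=\bar a$ and $c=\frac12$. The eigenlines of $B_\gm$ are spanned by the solutions that are even and odd about the maximum of $\rho$. These are ${}_2F_1(a,b;\frac12;x)$ and $\sqrt{-x}\,{}_2F_1(a+\frac12,b+\frac12;\frac32;x)$.

By the connection formula at $x=-\infty$, the ratio of their amplitudes is, up to conjugation, a real multiple of $\Gamma(\frac14-i\om_k)^2/\Gamma(\frac34-i\om_k)^2$, where $\Gamma$ now denotes Euler's function. By the reflection formula, this is a real multiple of $1+i\sinh2\pi\om_k$. On the other hand, $\chi_k$ is a real multiple of $1-4i\om_k$. Since $\sinh2\pi\om_k>4\om_k>0$, multiplication by $\chi_k$ maps the even line to neither eigenline.
\end{proof}

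\begin{proof}[Proof of Lemma \ref{reference}]
For almost every $m$ all connections are persistent. So if the lemma fails, there is a sequence of persistent connections with $m_1,m_2\to0$ and $m_1/m_2\to1$. Normalize the time and the scale so that $\min r_3=r_3(0)=1$.

If $r_1(0)$ were unbounded, the energy relation would force all velocities to tend to zero on $[0,6]$ along a subsequence. Then \eqref{ineq} for $j=3$ would give $6\le4\sqrt2$, which is false. So $r_1(0)$ and $r_2(0)$ are bounded, and \eqref{ineq} bounds the action of each $z_j$ on compact intervals.

A subsequence therefore converges locally uniformly, and the limit satisfies \eqref{ineq}. Since $r_3\ge1$, equation \eqref{pairs} and Levi-Civita regularization show that the limits of $z_1$ and $z_2$ are Kepler orbits, possibly with regularized collisions. Their angular momenta are opposite. Their energies are zero, since otherwise \eqref{ineq} fails on long intervals.

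On a long compact interval, the arguments of $z_1$ and $z_2$ along the sequence thus change by nearly $\pm2\pi$. In the rectilinear case this change takes place near the collision. By Lemma \ref{melnikov}, the arguments vary little outside this interval.

If the limiting angular momenta are nonzero, the two total changes differ by nearly $4\pi$. The triangle is equilateral at both ends, so the difference is a multiple of $2\pi/3$ and must equal $4\pi$. This contradicts Lemma \ref{melnikov}.

So the limits are rectilinear. The two light bodies move on rays from $m_3$ that make an angle $\pi/3$, and they collide with $m_3$ at different times. Rescale so that these times are $\mp1$. The two distances from $m_3$ are then $Ca$ and $Cb$, where $C=(9/2)^{1/3}$, $a=|t+1|^{2/3}$ and $b=|t-1|^{2/3}$. We have
\[
CL_3=\frac1a+\frac1b\pm\frac1{\sqrt{ab}}+\frac1{\sqrt{a^2-ab+b^2}},
\]
with the upper sign for $|t|<1$.

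For $t>0$ the last term is at least $1/a$. For $t>1$ we use $1/\sqrt{ab}\le\frac12(1/a+1/b)$, and for $0<t<1$ we use $1/\sqrt{ab}\ge1+t^2/3+2t^4/9$. Integration gives
\[
C\int_0^TL_3\,dt\ge6T^{1/3}+\Big(\tfrac32\,2^{1/3}-\tfrac{83}{45}\Big)+o(1),
\]
and the constant in parentheses is positive. But $L_3$ and $r_3$ are even in $t$, so \eqref{ineq} bounds the left side by $2C\sqrt{2r_3(T)}=6T^{1/3}+o(1)$. This is a contradiction.
\end{proof}

\begin{thebibliography}{99}

\bibitem{CM00} A. Chenciner and R. Montgomery, A remarkable periodic solution of the three-body problem in the case of equal masses, \emph{Ann. of Math.} 152 (2000), 881--901.

\bibitem{De89} B. Deng, The \v Sil'nikov problem, exponential expansion, strong $\lambda$-lemma, $C^1$-linearization, and homoclinic bifurcation, \emph{J. Differential Equations} 79 (1989), 189--231.

\bibitem{DM96} L. van den Dries and C. Miller, Geometric categories and o-minimal structures, \emph{Duke Math. J.} 84 (1996), 497--540.

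\bibitem{Mc74} R. McGehee, Triple collision in the collinear three-body problem, \emph{Invent. Math.} 27 (1974), 191--227.

\bibitem{Mi94} C. Miller, Expansions of the real field with power functions, \emph{Ann. Pure Appl. Logic} 68 (1994), 79--94.

\bibitem{Moe83} R. Moeckel, Orbits near triple collision in the three-body problem, \emph{Indiana Univ. Math. J.} 32 (1983), 221--240.

\bibitem{Moe89} R. Moeckel, Chaotic dynamics near triple collision, \emph{Arch. Rational Mech. Anal.} 107 (1989), 37--69.

\bibitem{Moe07} R. Moeckel, Symbolic dynamics in the planar three-body problem, \emph{Regul. Chaotic Dyn.} 12 (2007), 449--475.

\bibitem{MM13} R. Moeckel and R. Montgomery, Symmetric regularization, reduction and blow-up of the planar three-body problem, \emph{Pacific J. Math.} 262 (2013), 129--189.

\bibitem{MM15} R. Moeckel and R. Montgomery, Realizing all reduced syzygy sequences in the planar three-body problem, \emph{Nonlinearity} 28 (2015), 1919--1935; arXiv:1412.2263.

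\bibitem{MMS18} R. Moeckel, R. Montgomery and H. S\'anchez Morgado, Free time minimizers for the three-body problem, \emph{Celestial Mech. Dynam. Astronom.} 130 (2018); arXiv:1705.00723.

\bibitem{Mo98} R. Montgomery, The $N$-body problem, the braid group, and action-minimizing periodic solutions, \emph{Nonlinearity} 11 (1998), 363--376.

\bibitem{Mo02} R. Montgomery, Action spectrum and collisions in the planar three-body problem, in \emph{Celestial Mechanics}, Contemp. Math. 292, Amer. Math. Soc., 2002.

\bibitem{Mo24} R. Montgomery, \emph{Four Open Questions for the $N$-Body Problem}, Cambridge University Press, 2024.

\bibitem{Si52} C. L. Siegel, \"Uber die Normalform analytischer Differentialgleichungen in der N\"ahe einer Gleichgewichtsl\"osung, \emph{Nachr. Akad. Wiss. G\"ottingen Math.-Phys. Kl.} (1952), 21--30.

\bibitem{SM88} C. Sim\'o and R. Mart\'inez, Qualitative study of the planar isosceles three-body problem, \emph{Celestial Mech.} 41 (1988), 179--251.

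\bibitem{SS91} C. Sim\'o and A. Sus\'in, Connections between critical points in the collision manifold of the planar 3-body problem, in \emph{The Geometry of Hamiltonian Systems}, MSRI Publ. 22, Springer, 1991.

\bibitem{Ve01} A. Venturelli, Une caract\'erisation variationnelle des solutions de Lagrange du probl\`eme plan des trois corps, \emph{C. R. Acad. Sci. Paris S\'er. I} 332 (2001), 641--644.

\bibitem{Wa82} J. Waldvogel, Symmetric and regularized coordinates on the plane triple collision manifold, \emph{Celestial Mech.} 28 (1982), 69--82.

\bibitem{Yu17} G. Yu, Shape space Figure-8 solution of three body problem with two equal masses, \emph{Nonlinearity} 30 (2017); arXiv:1507.02892.

\end{thebibliography}

\end{document}
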